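# Non-convergent sequences of solutions to the massive Vafa-Witten equations on every closed 4-manifold

Claude

*Autonomous unpublished manuscript*

ABSTRACT: Every closed, oriented 4-manifold is shown to have an open set of metrics for which the Vafa-Witten equations, with any non-zero mass, have a divergent sequence of irreducible solutions on the product bundle. The renormalized limit is a $\mathbb Z/2$ harmonic self-dual 2-form that is branched along a union of tori. On a class of simply connected complex surfaces there are such sequences, again for an open set of metrics, whose members all have the same Morse index. The main tool is a four-dimensional gluing theorem that assumes no symmetry.

## 1. Introduction

Let $X$ denote a closed, connected, oriented Riemannian 4-manifold and let $P\to X$ denote a principal SO(3) bundle. The massive Vafa-Witten equations concern a connection $A$ on $P$ and a self-dual 2-form $\omega$ with values in $\mathrm{ad}(P)$:

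$$F_A^+-\tfrac12[\omega;\omega]-m\omega=0,\qquad d_A\omega=0 . \tag{1.1}$$

The case $m=0$ is from [VW]. The obstacle to counting solutions is that the integral of $|\omega|^2$ need not be bounded. Taubes [T1] proved that when it diverges along a sequence, a renormalized subsequence converges to a *$\mathbb Z/2$ harmonic self-dual 2-form* $(Z,\mathcal I,\nu)$. Here $Z$ is a closed set, $\mathcal I$ is a real line bundle on $X-Z$, and $\nu$ is a closed, self-dual, $\mathcal I$-valued 2-form whose norm extends by zero across $Z$.

Two hopes for the case $m\ne0$ are recorded in [T2] and [T3]. One is that the mass removes much of this non-compactness. The other is that the Morse index (a spectral flow) diverges whenever $\omega$ does, so that only solutions of large index can escape. The counterexamples in those papers are special. The solutions in [T2] are locally abelian. Their limits are not branched, and there are no such sequences on $S^4$ or $\mathbb{CP}^2$. The solutions in [T3] have branched limits, but $X$ is the product of a flat torus and a surface, and $m$ is small. This leaves open whether branched limits disappear when the topology is simple or the metric is generic. The theorems below say that they do not.

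Call $(Z,\mathcal I,\nu)$ *simple* when the following conditions hold:

- $Z$ is a non-empty, closed, oriented, embedded surface.
- $\mathcal I$ has holonomy $-1$ around each meridian of $Z$.
- $|\nu|$ is bounded above and below on $X-Z$ by positive multiples of $\mathrm{dist}(\cdot,Z)^{1/2}$.

These forms are the analogs of quadratic differentials with simple zeros. A sequence $(A_n,\omega_n)$ is said to *converge after renormalization* to $(Z,\mathcal I,\nu)$ when $\int|\omega_n|^2\to\infty$ and the gauge invariant tensors $\langle\omega_n\otimes\omega_n\rangle/\int|\omega_n|^2$ converge in $L^2$ to $\nu\otimes\nu/\int|\nu|^2$. This determines the limit in [T1]. A solution is *irreducible* when its stabilizer in the gauge group is finite.

**Theorem 1**: *Let $X$ be any closed, connected, oriented, smooth 4-manifold. There is a non-empty, $C^\infty$-open set of metrics on $X$ with the following property. For each metric in this set and each $m\neq0$, the equations in (1.1) have a sequence of irreducible solutions on the product bundle that converges after renormalization to a simple $\mathbb Z/2$ harmonic self-dual 2-form. Its branch set $Z$ is a union of tori.*

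The second theorem is a converse to the compactness theorem of [T1] for simple limits.

**Theorem 2**: *Let $(Z,\mathcal I,\nu)$ be simple for a metric $g$ on $X$.*

- *For each $m\ne0$, it is the renormalized limit of irreducible solutions to (1.1) for the metric $g$, on bundles that vary along the sequence.*
- *Suppose that the intersection form on $H^2(X-Z;\mathcal I)$ has a non-zero rational null vector. Then $g$ is in the closure of an open set of metrics with the following property. For each metric in the set and each $m\neq 0$, there is a sequence of irreducible solutions on one fixed bundle that converges after renormalization to a simple form near $(Z,\mathcal I,\nu)$.*

The third theorem concerns the Morse index.

**Theorem 3**: *Let $X$ be a simply connected projective surface with $K_X^2>0$ that has a smooth bicanonical curve, for example a smooth surface of degree at least 5 in $\mathbb{CP}^3$. Each Kähler metric on $X$ is in the closure of an open set of metrics with the following property. For each metric in the set and each $m\ne0$, there is a sequence of irreducible solutions on one fixed bundle, all with the same spectral flow, that converges after renormalization to a simple form.*

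Nothing is claimed here about limits with degenerate branching or with zeros off $Z$, nor about the spectral flow in Theorem 1.

With regard to earlier work: The model transverse to $Z$ is the fiducial solution of [MSWW], and its use for gluing in dimension three is due to Parker [P1], [P2]. The abelian solutions with large curvature that surround $Z$ are modeled on those in [T2] and [T3]. The new feature in dimension four is that the anti-self-dual part of their curvature is in general unbounded near $Z$. This changes the model at leading order, and it changes the obstruction theory. Two recent preprints are used as input: an existence theorem of Chen and He [CH] on $S^3$, and the deformation theorem of He, Parker and Walpuski [HPW], which builds on Donaldson's [D1]. The gluing theorem itself (Theorem 4 in Section 2c) uses neither.

None of the linear estimates in [T3] are used. In the setting of that paper, rotation of a circle factor gives a kernel element for the linearization at any solution that is not rotation invariant. This does not appear to be compatible with the eigenvalue bound in Proposition 6.2 of [T3]. Such directions are treated here by a variational argument, and Theorem 4 recovers the main theorem of [T3] for all $m\ne0$.

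The remaining sections are these.

2. *The singular limit data*
3. *The model on the normal plane*
4. *Approximate solutions*
5. *The linear operator*
6. *Solving the equations*
7. *Spectral flow*
8. *Regular data for open sets of metrics*
9. *Simple forms on any 4-manifold, and the proofs of Theorems 1–3*

### a) Notation and conventions

The fiber of $\mathrm{ad}(P)$ is identified with $\mathbb R^3$, with the cross product as bracket. The inner product $\langle\,,\rangle$ is extended complex bilinearly. The $L^2$ and $L^4$ norms are $\|\cdot\|$ and $\|\cdot\|_4$. The symbol $c_0$ denotes a constant greater than 1 that can increase between appearances. It can depend on $m$, the metric and the limit data, but not on the parameters $n$, $\varepsilon$ and $\theta$ introduced below.

An oriented orthonormal coframe $e^0,\dots,e^3$ gives the basis $\tau^k=\frac1{\sqrt2}(e^0\wedge e^k+e^i\wedge e^j)$ of $\Lambda^+$, with $(i,j,k)$ a cyclic permutation of $(1,2,3)$. In this basis, $\frac12[\omega;\omega]_k=\frac1{\sqrt2}[\omega_i,\omega_j]$.

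### b) The linearized equations

The solutions to (1.1) are the critical points $x=(A,\omega)$ of

$$W(x)=\int_X\Big(\langle\omega,F_A^+\rangle-\tfrac16\langle\omega,[\omega;\omega]\rangle-\tfrac m2|\omega|^2\Big).$$

Let $d_x\phi=(\nabla_A\phi,[\omega,\phi])$ denote the infinitesimal gauge action. Write $q=(\psi,\phi)$, where $\psi=(b,\varsigma)$ is a variation of $(A,\omega)$ and $\phi$ is a section of $\mathrm{ad}(P)$. The relevant self-adjoint operator is

$$\mathcal L_xq=\Big(\mathrm{Hess}_xW(\psi)+\tfrac1{\sqrt2}d_x\phi,\ \tfrac1{\sqrt2}d_x^*\psi\Big). \tag{1.2}$$

Let $D_x$ denote its $m=0$ version. Then $\sqrt2D_x=\sum\gamma_\mu\nabla_{A\mu}+\sum\gamma'_k[\omega_k,\cdot]$, where the seven endomorphisms $\gamma_\mu,\gamma'_k$ are anti-commuting orthogonal complex structures. Thus $2D_x^2$ is the sum of $\nabla_A^*\nabla_A-\sum[\omega_k,[\omega_k,\cdot]]$, a Riemannian curvature term, and commutators with the components of $F_A$, $\nabla_A\omega$ and $[\omega_j,\omega_k]$.

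Consider flat $\mathbb C^2$ with coordinates $z=x_0+ix_1$ and $w=x_2+ix_3$, and suppose that $\omega_1=0$. Set $\beta=\omega_2-i\omega_3$ and

$$\mathcal D_1=\nabla_{A0}+i\nabla_{A1},\qquad\mathcal D_2=\nabla_{A2}+i\nabla_{A3},\qquad\mathcal D_3=[\beta,\cdot].$$

The $m=0$ equations then say that

$$[\mathcal D_j,\mathcal D_k]=0\quad\text{and}\quad\textstyle\sum_j[\mathcal D_j,\mathcal D_j^*]=0. \tag{1.3}$$

Give $q$ the complex components $q_0=\phi+i\varsigma_1$, $q_1=b_0+ib_1$, $q_2=b_2+ib_3$ and $q_3=\varsigma_2-i\varsigma_3$. Writing out (1.2) shows that $\sqrt2D_xq$ has components $(\bar E_0,\dots,\bar E_3)$, where

$$E_0=\textstyle\sum_j\mathcal D_j^*q_j,\qquad E_k=\mathcal D_iq_j-\mathcal D_jq_i-\mathcal D_k^*q_0\quad\text{for }(i,j,k)\text{ cyclic}. \tag{1.4}$$

This formula keeps its form when a constant matrix from SU(3) acts on $(\mathcal D_1,\mathcal D_2,\mathcal D_3)$ and on $(q_1,q_2,q_3)$.

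## 2. The singular limit data

Fix $Z$ and $\mathcal I$ as in the definition of a simple form. The forms in this section have values in $\mathcal I$ and are defined on $X-Z$.

### a) Hodge theory

A punctured tubular neighborhood of $Z$ has no real $\mathcal I$-valued cohomology. Therefore $H^k=H^k(X-Z;\mathcal I)$ is also the compactly supported cohomology, and it is the anti-invariant cohomology of the branched double cover of $X$. The pulled back metric on that cover is bi-Lipschitz to a smooth metric, so $L^2$ Hodge theory applies [Te].

Suppose that $b$ and $db$ are in $L^2$ on $X-Z$. Then $db$ is the weak derivative of $b$ on the whole cover. Indeed, the error from cutting off a bounded test form at distance $\delta$ from $Z$ is at most a constant times the $L^2$ norm of $b$ within that distance. Call such a $db$ *exact*.

Let $\mathcal H^\pm$ denote the spaces of closed, (anti-)self-dual $L^2$ forms, and let $\Pi^\pm$ denote the orthogonal projections onto them. The following facts are used freely:

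- $H^2\cong\mathcal H^+\oplus\mathcal H^-$.
- An exact 2-form $e$ obeys $\Pi^\pm e=0$ and $\|e^+\|=\|e^-\|$.
- A self-dual $L^2$ form that is orthogonal to $\mathcal H^+$ is the self-dual part of an exact form.

### b) Behavior near $Z$

Identify a neighborhood of $Z$ with a disk bundle in the normal bundle using the exponential map. Let $w$ be a local holomorphic coordinate on $Z$ and let $z=re^{i\vartheta}$ be a complex linear coordinate on the normal fibers. Then $z^{1/2}$ is a section of $\mathcal I\otimes\mathbb C$. The notation $O(r^\mu)$ means that the bound also holds after any number of derivatives along smooth vector fields that are tangent to $Z$.

**Lemma 2.1**: *Each $\varsigma\in\mathcal H^+$ has the form*

$$\varsigma=\mathrm{Re}(a_\varsigma\,z^{-1/2}dz\wedge dw)+O(r^{1/2})$$

*with $a_\varsigma$ a smooth function of $w$. If $a_\varsigma=0$, then $\varsigma=\mathrm{Re}(B\,z^{1/2}dz\wedge dw)+O(r^{3/2})$ with $B$ smooth. The same holds for $\mathcal H^-$ with $d\bar w$ in place of $dw$. The coefficients and remainders vary smoothly with the cohomology class and the metric, provided that the normal planes to $Z$ and their conformal structures are fixed.*

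***Proof of Lemma 2.1***: Let $\mathcal P_g$ denote the $L^2$ projection onto the exact forms. That subspace does not depend on $g$, so $\mathcal P_g$ is an analytic function of $g\in C^0$. It is also natural under diffeomorphisms that preserve $Z$. Thus, if $V$ is tangent to $Z$,

$$L_V(\mathcal P_gf)=\mathcal P_g(L_Vf)+(\partial_g\mathcal P)(L_Vg)f .$$

A harmonic form is $f-\mathcal P_gf$ for a smooth, compactly supported $f$. By induction, all of its iterated Lie derivatives along such vector fields are in $L^2$ and depend smoothly on $g$. The Sobolev inequalities on dyadic shells then give $\varsigma=O(r^{-1})$.

Let $u=(\varsigma_2-i\varsigma_3,\ \varsigma_1)$. In the flat case, $d\varsigma=0$ says that $\partial_{\bar z}u_1=i\partial_wu_2$ and $\partial_{\bar z}u_2=-i\partial_w\bar u_1$. In general,

$$\partial_{\bar z}u=Tu+T'\bar u,$$

where $T$ and $T'$ are first order operators with smooth coefficients that differentiate only along vector fields tangent to $Z$.

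The Fourier modes of $u$ in $\vartheta$ are half-integers. Radial integration of each mode shows that if $\mu$ is an integer and both $u$ and $\partial_{\bar z}u$ are $O(r^\mu)$, then $u=c(w)z^{\mu+1/2}+O(r^{\mu+1})$. Both $c$ and the remainder depend linearly and continuously on $u$ and $\partial_{\bar z}u$.

The case $\mu=-1$ gives $u=az^{-1/2}+O(1)$. The second component of $a$ is zero because $u_2$ is real. Now $Tu+T'\bar u$ is $O(1)$ plus a sum of degree $-\frac12$ monomials $z^{j+1/2}\bar z^k$ with $k\ge0$ and their conjugates. Each of these has a $\partial_{\bar z}$-primitive of the same kind. Subtract these primitives and $az^{-1/2}$, and use the case $\mu=0$ to get the first assertion. If $a=0$, repeat the argument with $\mu=0$ and $\mu=1$. Reversing the orientation of $X$ gives the assertion about $\mathcal H^-$. ∎

### c) Regular data and the gluing theorem

*Limit data* consist of a simple form $\nu$ and an element $\eta\in\mathcal H^-$. Write $F=\nu+\eta$. The coefficient $B$ of $\nu$ is nowhere zero. Therefore each $\varsigma\in\mathcal H^+$ determines a normal vector field along $Z$ with $z$-component $2a_\varsigma/B$. Let $V_\varsigma$ be a smooth extension of it to $X$, so that $L_{V_\varsigma}\nu-\varsigma=O(r^{1/2})$.

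The self-dual part of $L_V\eta$ is in $L^2$ for any smooth $V$, because it is the image of $\eta$ under a bounded endomorphism. Define $\mathcal J:\mathcal H^+\to\mathcal H^+$ by

$$\mathcal J\varsigma=\varsigma-\Pi^+(L_{V_\varsigma}\eta)^+ . \tag{2.1}$$

This does not depend on the extension, since $L_V\eta$ is exact when $V$ is tangent to $Z$.

Suppose that $\varsigma'$ is closed, in $L^2$, and self-dual near $Z$ with an expansion as in Lemma 2.1. Apply Stokes' theorem to $\iota_{V_\varsigma}\eta\wedge\varsigma'$. This identifies $\int L_{V_\varsigma}\eta\wedge\varsigma'$ with a universal multiple of

$$\int_Z\mathrm{Re}\big(a_\varsigma a_{\varsigma'}a_\eta/B\big)\,i\,dw\wedge d\bar w. \tag{2.2}$$

In particular, $\mathcal J$ is symmetric. The data are said to be:

- *regular* if $\mathcal J$ is invertible, as is the case when $a_\eta=0$;
- *rational* if $\frac1{2\pi}[F]$ is a rational class;
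- *null* if $[F]^2=\|\nu\|^2-\|\eta\|^2$ is zero.

The line bundle $\mathcal I$ determines a square root of the normal bundle of $Z$, with fiber coordinate $z^{1/2}$. The unit vector $z^{1/2}/|z|^{1/2}$ identifies this square root with $\mathcal I\otimes\mathbb C$ off $Z$. This extends $\mathcal I\otimes\mathbb C$ to a complex line bundle $L_0$ on $X$. Let $P_0$ be the bundle with $\mathrm{ad}(P_0)=L_0\oplus\mathbb R$.

**Theorem 4**: *Let $(\nu,\eta)$ be regular, rational limit data, and let $m\ne0$. There is a positive integer $n_0$ such that, for each large multiple $n$ of $n_0$, there is a bundle $P_n$ with an irreducible solution $(A_n,\omega_n)$ to (1.1). These obey $m^2n^{-2}\langle\omega_n\otimes\omega_n\rangle\to\nu\otimes\nu$ in $L^2$. If the data are null, then $P_n\cong P_0$.*

Sections 3–6 prove this theorem. The setting of [T3] is the case where $F$ is the wedge product of a circle's length form with the imaginary part of the square root of a quadratic differential. Those data are null and have $a_\eta=0$.

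## 3. The model on the normal plane

### a) The model solution

Let $\sigma_1,\sigma_2,\sigma_3$ be the standard basis of $\mathbb R^3$. On $\mathbb C-0$, set $\sigma=\cos\frac\vartheta2\,\sigma_1+\sin\frac\vartheta2\,\sigma_2$ and $\sigma'=[\sigma_3,\sigma]$. Let $A^\infty=d-\frac12d\vartheta\,\sigma_3$, which is the connection that makes $\sigma$, $\sigma'$ and $\sigma_3$ parallel.

There is a solution to $v''+v'/t=\frac12t\sinh2v$ on $(0,\infty)$ with two properties. First, $v(|z|)+\frac12\log|z|$ is smooth on $\mathbb C$. Second, $v$ and its derivatives are bounded by multiples of $e^{-t}$ for $t\ge1$. (See [MSWW], or rescale the function in Lemma 3.3 of [T3].) Given $\varepsilon\in(0,1]$, write $v$ for $v(r/\varepsilon)$ and set

$$\sigma_\varepsilon=\cosh v\,\sigma+i\sinh v\,\sigma',\qquad A^\varepsilon=A^\infty-(r\partial_rv)\,d\vartheta\,\sigma_3,\qquad\beta_\varepsilon=\varepsilon^{-3/2}z^{1/2}\sigma_\varepsilon. \tag{3.1}$$

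Note that

$$2z^{1/2}\sigma_\varepsilon=r^{1/2}e^v(\sigma_1+i\sigma_2)+r^{-1/2}e^{-v}z\,(\sigma_1-i\sigma_2).$$

Thus $A^\varepsilon$ and $\beta_\varepsilon$ are smooth on $\mathbb C$, and $\beta_\varepsilon$ is nowhere zero. Let $\nabla$ denote the covariant derivative of $A^\varepsilon$, and set $\mathcal D=\nabla_0+i\nabla_1$ and $\Phi=[\beta_\varepsilon,\cdot]$. The equation for $v$ gives

$$[\mathcal D,\Phi]=0\quad\text{and}\quad[\mathcal D,\mathcal D^*]+[\Phi,\Phi^*]=0. \tag{3.2}$$

### b) Estimates

Let $E^\perp$ denote the version of (1.4) on $\mathbb C$ with $(\mathcal D_1,\mathcal D_2,\mathcal D_3)=(\mathcal D,0,\Phi)$. It splits into two systems:

- $E_0=\mathcal D^*q_1+\Phi^*q_3$ and $E_2=\Phi q_1-\mathcal Dq_3$.
- $E_1=-\Phi q_2-\mathcal D^*q_0$ and $E_3=\mathcal Dq_2-\Phi^*q_0$.

Set $\rho=(r^2+\varepsilon^2)^{1/2}$ and $|q|_*^2=|\nabla q|^2+|[\mathrm{Re}\,\beta_\varepsilon,q]|^2+|[\mathrm{Im}\,\beta_\varepsilon,q]|^2$. Note that

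$$|q|_*\ge\varepsilon^{-3/2}r^{1/2}|[\sigma,q]|. \tag{3.3}$$

**Lemma 3.1**: *The following bounds hold for smooth, compactly supported $q$ on $\mathbb C$.*

a) $\|\rho^\mu|q|_*\|\le c_\mu(\|\rho^\mu E^\perp q\|+\|\rho^{\mu-1}q\|)$ *for each real $\mu$, with $c_\mu$ independent of $\varepsilon$.*

b) $\|\rho^{-1}q_j\|+\||q_j|_*\|\le c_0\|E^\perp q\|$ *for $j=0$ and $j=2$.*

c) $\|\rho^{-2/5}q\|\le c_0\|\rho^{3/5}E^\perp q\|$.

d) $\|q\|_4\le c_0\,\varepsilon^{-1/10}(\ell^{1/2}\|E^\perp q\|+\ell^{-1/2}\|q\|)$ *for each $\ell\in(0,1]$.*

*Moreover, the operator $q\mapsto\overline{E^\perp q}$ has a real linear right inverse $G$ that obeys*

$$\|\rho^{-3/5}Gf\|+\|\rho^{2/5}|Gf|_*\|\le c_0\|\rho^{2/5}f\|. \tag{3.4}$$

***Proof of Lemma 3.1***: The proof has five parts. Items a)–c) are scale invariant, so take $\varepsilon=1$ in Parts 1–4.

*Part 1*: The Bochner-Weitzenböck formula writes $\|E^\perp q\|^2-\||q|_*\|^2$ as the integral of a quadratic form in $q$. Where $r\ge1$, this form is bounded by $c_0(r^{-1/2}|[\sigma,q]|^2+e^{-r/2}|q|^2)$. By (3.3), it is bounded everywhere by $\frac12|q|_*^2+c_0\rho^{-2}|q|^2$. Apply this to $\rho^\mu q$ to get Item a).

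*Part 2*: By (3.2), $\|E_1\|^2+\|E_3\|^2=\||q_0|_*\|^2+\||q_2|_*\|^2$. For Item b), it remains to prove that $\|\rho^{-1}p\|\le c_0\||p|_*\|$. Where $r\geq1$, the part of $p$ orthogonal to $\sigma$ is controlled by (3.3). The function $\langle\sigma,p\rangle$ changes sign around each circle, so its $L^2$ norm on a circle is at most twice that of its $\vartheta$-derivative. The Poincaré inequality handles the unit disk.

*Part 3*: Where $r\ge1$, the components of $\langle\sigma,E^\perp q\rangle$ are $\pm2\partial_z$ or $\pm2\partial_{\bar z}$ applied to the components of $\langle\sigma,q\rangle$, up to an error bounded by $c_0e^{-r/2}|q|$. A function $f$ with compact support in $\mathbb C-0$ and half-integer Fourier modes obeys

$$\|r^{-2/5}f\|\le c_0\|r^{3/5}\partial_{\bar z}f\|.$$

To see this, use the variable $\log r$ and note that $\frac35$ is not a half-integer. The same bound holds with $\partial_z$. The part of $q$ orthogonal to $\sigma$ is controlled by (3.3) and Item a) with $\mu=-\frac9{10}$. Together these give

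$$\|\rho^{-2/5}q\|\le c_0\big(\|\rho^{3/5}E^\perp q\|+\|\rho^{-1}q\|\big).$$

By Rellich's lemma, Item c) can fail only if there is a non-zero $q$ with $E^\perp q=0$ and $\rho^{-2/5}q\in L^2$.

*Part 4*: Let $q$ be such a solution, and write $\beta=\beta_1$. Item b), applied with cut-off functions, gives $q_0=q_2=0$. The function $\langle\beta,q_3\rangle$ is holomorphic because $E_2=0$, and $\langle\bar\beta,q_1\rangle$ is anti-holomorphic because $E_0=0$. Both are square integrable against $\rho^{-9/5}$, so both are zero.

It follows that $|\langle\sigma,q\rangle|\le c_0e^{-r}|q|$ for large $r$, and so $|q|_*\ge c_0^{-1}r^{1/2}|q|$ there. Repeated use of Item a) with cut-off functions, and then elliptic regularity, show that $q$ and its derivatives decay faster than any power of $r$.

Since $\langle\beta,q_3\rangle=0$, the section $p=-[\bar\beta,q_3]/|\beta|^2$ obeys $\Phi p=q_3$. The equation $E_2=0$ now says that $\Phi(q_1-\mathcal Dp)=0$. Thus $q_1-\mathcal Dp=f\beta$ for a rapidly decaying function $f$. Add $h\beta$ to $p$, where $h$ is a bounded solution to $2\partial_{\bar z}h=f$. Then $q_1=\mathcal Dp$ and $q_3=\Phi p$. Integration by parts identifies $\|q_1\|^2+\|q_3\|^2$ with the $L^2$ product of $p$ and $E_0$, which is zero. This proves Item c).

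*Part 5*: The operator $q\mapsto\overline{E^\perp q}$ is symmetric. Item c) and the Riesz representation theorem therefore give $G$ with the bound on $\rho^{-3/5}Gf$. Item a) with $\mu=\frac25$ gives the rest of (3.4).

For Item d), use the Sobolev inequalities

$$\|q\|_4\le c_0(\ell^{1/2}\|\nabla q\|+\ell^{-1/2}\|q\|),\qquad\|q\|_4\le c_0(\|\rho^{1/2}\nabla q\|+\|\rho^{-1/2}q\|). \tag{3.5}$$

The second is proved by summing over dyadic annuli. If $\rho\ge\ell$ on the support of $q$, then Item d) follows from the first inequality and Item a) with $\mu=0$. If $\rho\le4\ell$ on the support, then the second inequality and Items a) and c) bound $\|q\|_4$ by

$$c_0\,\varepsilon^{-1/10}\|\rho^{3/5}E^\perp q\|\le c_0\,\varepsilon^{-1/10}\ell^{1/2}\|E^\perp q\|.$$

A cut-off function with gradient at most $c_0/\ell$ reduces the general case to these two. ∎

## 4. Approximate solutions

Fix $m\ne0$ and regular, rational limit data. Set $\varepsilon=n^{-2/3}$.

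### a) The singular solutions

Radial integration of $F$ from $Z$ gives a primitive $\alpha$ for $F$ on a tubular neighborhood $U$. By Lemma 2.1,

$$\alpha=\mathrm{Re}\,\alpha_0+\alpha_1\quad\text{and}\quad\nu=\mathrm{Re}\,\nu_0+\nu_1 .$$

Here $\alpha_0=2a_\eta z^{1/2}d\bar w$. The form $\nu_0$ is $z^{1/2}$ times a smooth, complex, self-dual form that equals $B\,dz\wedge dw$ along $Z$. Both $\alpha_1$ and $\nu_1$ are $O(r^{3/2})$.

Off $Z$, the bundle $\mathrm{ad}(P_0)$ is $\mathcal I\oplus\mathcal I\oplus\mathbb R$. Let $\sigma,\sigma',\sigma_3$ denote the corresponding unit sections and let $A^\infty$ denote the flat connection. Near $Z$, these agree with their namesakes in Section 3.

Let $\chi$ be a cut-off function that equals 1 on $U$ and is supported in a slightly larger tube. Choose $n_0$ so that the class of $\frac{n_0}{2\pi}(F-d(\chi\alpha))$ is twice an integral class with support outside $U$. For $n$ a multiple of $n_0$, there is then an $\mathcal I$-twisted circle bundle with connection, trivialized on $U$, whose curvature is $n(F-d(\chi\alpha))$. Twist the plane bundle orthogonal to $\sigma$ by it, and add $n\chi\alpha\sigma$ to the connection.

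The result is a bundle $P_n$ that is identified with $P_0$ on $U$, and a connection on $X-Z$ with curvature $nF\sigma$ for which $\sigma$ is parallel. This connection and $\omega=\frac nm\nu\sigma$ solve (1.1) on $X-Z$.

The twist is by an even class, so $w_2(P_n)=w_2(P_0)$. By Chern-Weil theory, $p_1(P_n)-p_1(P_0)$ is a multiple of $n^2[F]^2$. Thus $P_n\cong P_0$ when the data are null [DW].

### b) Smoothing along $Z$

In a chart, write the metric along $Z$ as $\mu_1^{-2}|dz|^2+\mu_2^{-2}|dw|^2$. Use a smooth orthonormal frame that is proportional along $Z$ to the coordinate frame. In this frame, the leading term of the $\omega_2-i\omega_3$ component of $\frac1m\nu$ is $\beta_0z^{1/2}$, with $\beta_0(w)\ne0$. The leading term of $\alpha(e_2)+i\alpha(e_3)$ is $\lambda\beta_0z^{1/2}$ for a smooth function $\lambda(w)$. Set $s=(1+|\lambda|^2)^{1/2}$.

Multiplying $z$ by a function of $w$ multiplies $\beta_0/\mu_1$ by a factor whose modulus is the $-\frac32$ power of that function's modulus. So $z$ can be chosen with

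$$s\beta_0=\mu_1. \tag{4.1}$$

This condition determines $r=|z|$ independently of the chart. Use this $r$ from now on. Let $d\vartheta$ denote the angular form of a unitary connection on the normal bundle.

Multiply $v(r/\varepsilon)$ by a fixed cut-off function that is supported in $U$ and equals 1 near $Z$. Use the result as $v$ in the formula for $\sigma_\varepsilon$. Let $\chi_\varepsilon$ be a function of $r/\varepsilon$ that is 0 for $r\le\varepsilon$ and 1 for $r\ge2\varepsilon$. Replace the singular solution on $U$ by

$$A=A^\infty-(r\partial_rv)\,d\vartheta\,\sigma_3+n\big(\mathrm{Re}(\alpha_0\sigma_\varepsilon)+\chi_\varepsilon\alpha_1\sigma\big),\qquad\omega=\tfrac nm\big(\mathrm{Re}(\nu_0\sigma_\varepsilon)+\chi_\varepsilon\nu_1\sigma\big). \tag{4.2}$$

This defines a smooth pair $x_0$ on $P_n$.

Choose closed $\mathcal I$-valued 1-forms $h_1,\dots,h_N$ with support outside $U$ that represent a basis of $H^1$. Choose them so that their classes relative to $U$ are $2\pi$ times integral classes. Set $\hat h_i=(h_i\sigma,0)$ and

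$$x_\theta=x_0+\textstyle\sum\theta_i\hat h_i\quad\text{for }\theta\in\mathbb R^N .$$

Translating $\theta$ by an element of $\mathbb Z^N$ changes $x_\theta$ by a gauge transformation that fixes each $\hat h_i$. It is therefore enough to make estimates for $\theta\in[0,1]^N$.

In a chart, let $\nabla_w$ denote the ordinary derivative in the $w$ directions. Also replace $(q_2,q_3)$ by

$$\big(s^{-1}(q_2-\lambda q_3),\ s^{-1}(\bar\lambda q_2+q_3)\big), \tag{4.3}$$

which is a rotation in SU(2). Let $E^\parallel$ denote the version of (1.4) with $(\mathcal D_1,\mathcal D_2,\mathcal D_3)=\frac{2\mu_2}s(0,\partial_{\bar w},\bar\lambda\partial_{\bar w})$. Write $\mathcal L=\mathcal L_{x_\theta}$ and $f=\nabla W(x_\theta)$.

**Lemma 4.1**: *The error $f$ is supported in $U$, and in each chart*

$$|f|+|\nabla_wf|\le c_0\,\varepsilon^{-1}e^{-r/c_0\varepsilon}.$$

*Near $Z$, and in the components (4.3),*

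$$\sqrt2\,\mathcal Lq=\overline{\mu_1E^\perp q+E^\parallel q}+\mathfrak e(q),\qquad|\mathfrak e(q)|\le c_0\big(\rho|q|_*+\rho|\nabla_wq|+|q|\big). \tag{4.4}$$

***Proof of Lemma 4.1***: By (4.1), the leading terms of (4.2) give

$$\mathcal D_1=\mu_1\mathcal D,\qquad\mathcal D_2=2\mu_2\partial_{\bar w}+\lambda s^{-1}\mu_1\Phi,\qquad\mathcal D_3=s^{-1}\mu_1\Phi .$$

The rotation (4.3) turns the last two into $\frac{2\mu_2}s\partial_{\bar w}$ and $\frac{2\mu_2}s\bar\lambda\partial_{\bar w}+\mu_1\Phi$. This accounts for the main terms in (4.4). The other terms are of four sorts:

- Main terms multiplied by a function bounded by $c_0r$. These come from the metric, the frame and $\nu_0$.
- Commutators with $n\chi_\varepsilon\alpha_1\sigma$ and $n\chi_\varepsilon\nu_1\sigma$. These are bounded by $c_0r|q|_*$, by (3.3).
- The mass term, the Christoffel symbols and the derivatives of the rotation.
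- The term from the horizontal part of $d\vartheta$, which is bounded because $r\partial_rv$ is.

This proves (4.4).

With $\lambda$, $\mu_1$ and $\mu_2$ frozen at a point of $Z$, the leading terms solve (1.3) exactly, by (3.2). Where $r\le2\varepsilon$, the individual terms of the frozen equations have size $\varepsilon^{-2}$, and they cancel. Every other term of $f$ has size at most $c_0\varepsilon^{-1}$. This is because it has a factor of $r$, or because a $z$-derivative or a field of size $\varepsilon^{-1}$ is replaced by a $w$-derivative or a bounded quantity.

Where $r\ge2\varepsilon$, subtract from $f$ the gradient of $W$ at the singular solution, which is zero. The frozen terms again cancel, because the frozen equations also hold with $v=0$. The remaining terms are bounded as before, up to powers of $r/\varepsilon$, and each now has a factor that decays like $v$. Differentiation in $w$ does not affect these bounds, since $\varepsilon$ and $v$ are independent of $w$. ∎

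## 5. The linear operator

Extend $\rho$ to a function on $X$ that is bounded below away from $Z$. Assume from now on that $n$ is large.

### a) A priori estimates

**Lemma 5.1**: *Let $\mathcal N(q)=\|\mathcal Lq\|+\|q\|$. Each of the following is at most $c_0\mathcal N(q)$:*

- $\|\rho^{-2/5}q\|$ *and* $\varepsilon^{1/10}\|q\|_4$.
- *The $L^2$ norms of $\nabla_Aq$ and $n[\sigma,q]$ on a given compact subset of $X-Z$. Here $c_0$ depends on the subset.*
- *The $L^2$ norms, in each small chart along $Z$, of $\nabla_wq$, $\rho|q|_*$, $|q_0|_*$ and $|q_2|_*$. Here the components are those in (4.3).*

***Proof of Lemma 5.1***: A fixed partition of unity reduces the problem to two cases.

Suppose first that $q$ is supported in a fixed compact subset of $X-Z$. There, $x_\theta$ is abelian up to exponentially small terms. The commutator terms in the Bochner-Weitzenböck formula therefore contribute at most $c_0(n\|[\sigma,q]\|^2+\|q\|^2)$. Meanwhile $|[\omega,q]|^2\ge c_0^{-1}n^2|[\sigma,q]|^2$ up to exponentially small terms, because $\nu$ has no zeros. This gives the second bullet, and the Sobolev inequality gives the $L^4$ bound.

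Suppose next that $q$ is supported in a chart of small diameter $\delta$ centered on $Z$. Freeze the coefficients of $\mu_1E^\perp+E^\parallel$ and call the result $E'$. This is a version of (1.4) in which $\mathcal D_2$ is a constant multiple of $\partial_{\bar w}$. It commutes with $\mathcal D_1$, $\mathcal D_3$ and their adjoints. Hence the cross terms that involve $\mathcal D_2$ in $\|E'q\|^2$ cancel in pairs after integration by parts. For example, the real part of the product of $\mathcal D_1^*q_1$ with $\mathcal D_2^*q_2$ cancels that of $\mathcal D_1q_2$ with $-\mathcal D_2q_1$. It follows that $\|E'q\|\ge\|\mathcal D_2q\|$, and thus

$$\|\nabla_wq\|+\|E^\perp q\|\le c_0\|E'q\|.$$

By (4.4) and Item a) of Lemma 3.1 with $\mu=1$,

$$\|E'q\|\le c_0\,\mathcal N(q)+c_0\delta\,(\|\nabla_wq\|+\|E^\perp q\|).$$

Fix $\delta$ small enough to conclude that $\|\nabla_wq\|+\|E^\perp q\|\le c_0\mathcal N(q)$. Items a)–c) of Lemma 3.1, applied in each normal plane, now give everything but the $L^4$ bound.

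For the $L^4$ bound, let $\hat q(z,\xi)$ be the Fourier transform in $w$. The embedding $H^{1/2}(\mathbb R^2)\subset L^4$ and Minkowski's inequality give

$$\|q\|_4^2\le c_0\int(1+|\xi|)\,\|\hat q(\cdot,\xi)\|_{L^4(\mathbb C)}^2\,d\xi .$$

The operator $E^\perp$ is independent of $w$. Item d) of Lemma 3.1 with $\ell=(1+|\xi|)^{-1}$ therefore bounds the right hand side by $c_0\varepsilon^{-1/5}(\|E^\perp q\|+\|\nabla_wq\|+\|q\|)^2$. ∎

The bound on $\rho^{-2/5}q$ prevents $L^2$ mass from concentrating along $Z$. Rellich's lemma thus has the following consequence. If $n\to\infty$ and $\mathcal N(q_n)$ is bounded, then $[\sigma,q_n]\to0$ in $L^2$, and a subsequence of $\langle\sigma,q_n\rangle$ converges in $L^2$. For a given bound on $\mathcal N$, the possible limits form a precompact subset of $L^2$, which cannot contain an infinite orthonormal set. Therefore:

*The number of eigenvalues of $\mathcal L$ in any fixed bounded interval is bounded independently of $n$.* (5.1)

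### b) Invertibility

The sections $\hat h_i$ account for the small eigenvalues of $\mathcal L$. To remove them, define the self-adjoint operator

$$\hat{\mathcal L}(q,t)=\Big(\mathcal Lq-\textstyle\sum t_i\hat h_i,\ \ -\big(\langle q,\hat h_i\rangle_{L^2}\big)_{i=1,\dots,N}\Big)\quad\text{on }L^2\oplus\mathbb R^N.$$

**Proposition 5.2**: *If $n$ is large, then $\hat{\mathcal L}$ is invertible and*

$$\|q\|+|t|+\varepsilon^{1/10}\|q\|_4\le c_0\|\hat{\mathcal L}(q,t)\|.$$

***Proof of Proposition 5.2***: By Lemma 5.1, it is enough to bound $\|q\|+|t|$. If there is no such bound, then there is a sequence with $\|q_n\|+|t_n|=1$ and $\hat{\mathcal L}(q_n,t_n)\to0$. A subsequence converges to a non-zero limit $((b,\varsigma,\phi),t)$, where $b$, $\varsigma$ and $\phi$ are $\mathcal I$-valued $L^2$ forms. On $X-Z$ they obey

$$d^*\varsigma+\tfrac1{\sqrt2}d\phi=\textstyle\sum t_ih_i,\qquad d^+b=m\varsigma,\qquad d^*b=0,$$

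and $b$ is $L^2$-orthogonal to each $h_i$. The third bullet of Lemma 5.1 gives two further facts near $Z$:

- The $w$-derivatives of all components, and $r$ times their $z$-derivatives, are in $L^2$.
- All first derivatives of $\phi$ and of $(b_2+ib_3)-\lambda(\varsigma_2-i\varsigma_3)$ are in $L^2$.

Since $d\phi\in L^2$, so is $d^*\varsigma$. The latter is then orthogonal to all closed $L^2$ forms, and the first equation forces it to vanish. Thus $\sum t_ih_i$ is exact, so $t=0$. Then $d\phi=0$, and $\phi=0$ because $\mathcal I$ is non-trivial. In particular, $\varsigma\in\mathcal H^+$.

Let $V=V_\varsigma$ and $b'=b-m\,\iota_VF$. By the definitions of $\lambda$ and $V$, the form $m\,\iota_VF$ has components along $Z$ given by $\lambda(\varsigma_2-i\varsigma_3)+O(r^{1/2})$. Its normal components are $O(r^{1/2})$. The two bullets above then imply that all components of $db'$ are in $L^2$, except perhaps the $e^0\wedge e^1$ component. That one is in $L^2$ too, because

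$$d^+b'=m\varsigma-m(L_VF)^+$$

is in $L^2$. So $db'$ is exact and $\Pi^+d^+b'=0$. The form $L_V\nu$ is also exact, and therefore $\mathcal J\varsigma=0$. Since the data are regular, $\varsigma=0$.

Now take $V=0$. Then $db$ is exact with $d^+b=0$, so $db=0$. Thus $b$ is a harmonic $L^2$ form. It is orthogonal to representatives of a basis of $H^1$, so it is zero. This is a contradiction. ∎

## 6. Solving the equations

This section proves Theorem 4. The proof has four parts.

*Part 1*: The $L^2$ norm of $f$ does not tend to zero, so Proposition 5.2 cannot be used directly. Even so, the $q$-component of $\hat{\mathcal L}^{-1}(f,0)$ has $L^4$ norm at most $c_0\varepsilon^{3/10}$.

To prove this, write $f$ as an exponentially small term plus a sum of terms $f_j$ that are supported in small charts. Lemma 4.1 gives

$$\|\rho^{2/5}f_j\|+\|\rho^{2/5}\nabla_wf_j\|\le c_0\varepsilon^{2/5}.$$

Let $q^j$ be $G(\sqrt2\mu_1^{-1}f_j)$ times a fixed cut-off function of $r$ that equals 1 on the support of $f_j$. Here $G$ acts in each normal plane, so it commutes with $\nabla_w$. Then (3.4) and (4.4) give $\|\mathcal Lq^j-f_j\|\le c_0\varepsilon^{2/5}$.

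The bound (3.4) for $q^j$ and $\nabla_wq^j$, the second inequality in (3.5), and the Sobolev inequality in $w$ give $\|q^j\|_4\le c_0\varepsilon^{2/5}$. The support of $q^j$ is disjoint from that of each $\hat h_i$. Applying Proposition 5.2 to $f-\sum\mathcal Lq^j$ now proves the claim.

*Part 2*: Fix $\theta$ and write $x=x_\theta$. Consider the following equations for $(\psi,\phi,t)$:

$$\nabla W(x+\psi)+\tfrac1{\sqrt2}d_x\phi=\textstyle\sum t_i\hat h_i,\qquad d_x^*\psi=0,\qquad\langle\psi,\hat h_i\rangle_{L^2}=0. \tag{6.1}$$

They say that $\hat{\mathcal L}(q,t)=-(f+\psi\#\psi,\,0)$, where $\#$ is a fixed bilinear bundle map. Note that $\|\psi\#\psi'\|\le c_0\|\psi\|_4\|\psi'\|_4$.

By Part 1 and Proposition 5.2, the corresponding fixed point map sends the $L^4$ ball of radius $\varepsilon^{1/5}$ into the ball of radius $c_0\varepsilon^{3/10}$. Its Lipschitz constant there is at most $c_0\varepsilon^{1/10}$. So (6.1) has a unique solution in that ball, and

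$$\|\psi\|_4\le c_0\varepsilon^{3/10}. \tag{6.2}$$

The solution is smooth by elliptic regularity, and it depends smoothly on $\theta$.

*Part 3*: By uniqueness and gauge invariance, the function $\theta\mapsto W(x_\theta+\psi_\theta)$ is $\mathbb Z^N$-periodic. Let $\theta$ be a critical point. Set $y=x+\psi$ and

$$R=\nabla W(y)=\textstyle\sum t_i\hat h_i-\tfrac1{\sqrt2}d_x\phi .$$

The claim is that $R=0$. The operator $\hat{\mathcal L}$ sends $((0,\phi),t)$ to $-R$, so Proposition 5.2 gives

$$|t|+\|\phi\|+\varepsilon^{1/10}\|\phi\|_4\le c_0\|R\|. \tag{6.3}$$

Since $\theta$ is critical, $R$ is orthogonal to each $\hat h_j+\partial_{\theta_j}\psi$. Differentiate the two constraints in (6.1). This shows that $\partial_{\theta_j}\psi$ is orthogonal to each $\hat h_i$, and that $|d_x^*\partial_{\theta_j}\psi|\le c_0|\psi|$. Therefore

$$|\langle R,\hat h_j\rangle_{L^2}|\le c_0\|\phi\|\,\|\psi\|.$$

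Gauge invariance of $W$ says that $R$ is orthogonal to $d_y\phi$. Therefore

$$|\langle R,d_x\phi\rangle_{L^2}|\le c_0\|R\|\,\|\psi\|_4\|\phi\|_4 .$$

These two bounds with (6.2) and (6.3) give $\|R\|^2\le c_0\varepsilon^{1/5}\|R\|^2$. Thus $R=0$, and $y$ solves (1.1).

*Part 4*: Suppose that $d_y\phi'=0$. Proposition 5.2 gives

$$\|\phi'\|_4\le c_0\varepsilon^{-1/10}\|d_x\phi'\|\le c_0\varepsilon^{1/5}\|\phi'\|_4,$$

so $\phi'=0$. Thus $y$ is irreducible. Finally, (4.2) and (6.2) show that $\frac mn\omega_n-\nu\sigma$ tends to zero in $L^4$. This gives the asserted convergence. ∎

## 7. Spectral flow

Suppose that the data are null, and fix an isomorphism $P_n\cong P_0$. The spectral flow of a solution $y$ is that along the straight path from $\mathcal L_{(A_0,0)}$ to $\mathcal L_y$, where $A_0$ is a fixed connection. Any fixed convention can be used for kernels at the endpoints.

**Proposition 7.1**: *Suppose that $\Lambda^+$ has a Lipschitz unit section $\tau$ that is orthogonal to $\nu$ everywhere on $X-Z$. Then the spectral flow of the solutions from Theorem 4 is bounded independently of $n$.*

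***Proof of Proposition 7.1***: The first step is a stability statement. Let $S$ be a symmetric endomorphism with

$$\|Sq\|\le\tfrac12\|\mathcal Lq\|+c_0\|q\|.$$

Then the spectral flow from $\mathcal L$ to $\mathcal L+S$ is bounded, and so is the dimension of the kernel of $\mathcal L+S$. To see why, let $\Pi$ be the spectral projection of $\mathcal L$ for the interval $[-4c_0,4c_0]$. It has bounded rank by (5.1). The operator $\mathcal L'=\mathcal L+12c_0\Pi$ obeys $\|\mathcal L'q\|\ge\max(\|\mathcal Lq\|,4c_0\|q\|)$. So $\mathcal L'+uS$ is invertible for all $u\in[0,1]$. A perturbation of finite rank changes the spectral flow by at most its rank, and the statement follows.

Now use frames with $\tau^1=\tau$. Let $\Theta$ denote multiplication of $q_0,\dots,q_3$ by $i$. This is a well defined, orthogonal, Lipschitz endomorphism. By (1.4), it anti-commutes with the symbol of $D_x$ and with the terms that involve $\omega_2$ and $\omega_3$. For any pair $x$, the self-adjoint operator

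$$D'_x=\tfrac12(D_x+\Theta D_x\Theta)$$

anti-commutes with $\Theta$. It differs from $\mathcal L_x$ by an endomorphism bounded by $c_0(1+|\langle\tau,\omega\rangle|)$. Each $D'_x$ has symmetric spectrum. The spectral flow along any path of these operators is therefore bounded by the dimensions of the kernels at its ends.

The function $|\langle\tau,\omega\rangle|$ is uniformly bounded for the pair $x_\theta$. Indeed, along $Z$ the section $\tau$ is orthogonal to the real and imaginary parts of $dz\wedge dw$. So $|\langle\tau,\nu_0\rangle|\le c_0r^{3/2}$. Since $\langle\tau,\nu\rangle=0$, the formula (4.2) gives

$$|\langle\tau,\omega\rangle|\le c_0\,nr^{3/2}\big(|\sigma_\varepsilon-\sigma|+1-\chi_\varepsilon\big)\le c_0 .$$

Compute the spectral flow along the path

$$\mathcal L_{(A_0,0)}\ \to\ D'_{(A_0,0)}\ \to\ D'_{x_\theta}\ \to\ \mathcal L_{x_\theta}\ \to\ \mathcal L_y .$$

The first segment is independent of $n$. The stability statement applies to the third segment. It also bounds the kernel of $D'_{x_\theta}$, which takes care of the second segment. It applies to the fourth as well, because Lemma 5.1 and (6.2) give $\|(\mathcal L_y-\mathcal L)q\|\le c_0\varepsilon^{1/5}\mathcal N(q)$. ∎

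## 8. Regular data for open sets of metrics

### a) Making the data rational, null and regular

**Lemma 8.1**: *Let $\nu$ be simple for the metric $g$, and suppose that $H^2$ has a non-zero rational null vector. There are metrics arbitrarily $C^\infty$-close to $g$, and equal to $g$ near $Z$, for which a multiple of $\nu$ is part of regular, rational, null limit data.*

***Proof of Lemma 8.1***: A small section $k$ of $\mathrm{Hom}(\Lambda^-,\Lambda^+)$ with compact support in $X-Z$ defines a conformal structure. Its anti-self-dual bundle is the graph of $k$ and its self-dual bundle is the graph of $k^T$. The form $\nu$ stays self-dual if $k^T\nu=0$, and an anti-self-dual form $\eta$ stays so if $k\eta=0$.

The following observation is used several times. Suppose that two closed forms of the same duality are pointwise proportional on an open set where the second is non-zero. Then the ratio is locally constant there, because the second form is symplectic. By unique continuation, the first form is a constant multiple of the second on all of $X-Z$.

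*Part 1*: The intersection form on $H^2$ is indefinite, so there is $\eta_0\in\mathcal H^-$ with $\|\eta_0\|=\|\nu\|$. Let $\mathfrak c_0=[\nu+\eta_0]$. For $k$ with $k^T\nu=0$ and $\mathfrak c\in H^2$, consider the self-dual harmonic part of $\mathfrak c$ modulo $\mathbb R\nu$.

The derivative of this in $k$ at $(0,\mathfrak c_0)$ pairs with an element $\varsigma\in\mathcal H^+$ orthogonal to $\nu$ to give $-\int\langle k\eta_0,\varsigma\rangle$. If this vanishes for all such $k$, then $\varsigma$ is pointwise proportional to $\nu$ where $\eta_0\ne0$, and so $\varsigma=0$. Thus the derivative is surjective. By the implicit function theorem, each $\mathfrak c$ near $\mathfrak c_0$ has self-dual part a multiple of $\nu$ for some small $k$.

A non-degenerate rational quadratic form with one rational null vector has a dense set of them in its real null cone. So $\frac1{2\pi}\mathfrak c$ can be taken rational and null. Rename the resulting data $(\nu,\eta)$, and note that $\eta\neq0$.

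*Part 2*: Suppose that $\varsigma\ne0$ and $\mathcal J\varsigma=0$. Let $V=V_\varsigma$. Then $(L_V\eta)^+-\varsigma$ is the self-dual part of an exact form $db_1$. Hence

$$d(\iota_V\eta-b_1)=\varsigma+\eta',$$

where $\eta'$ is closed and anti-self-dual on $X-Z$.

Deform the conformal structure by $uk$, where $u$ is small and $k\eta=k^T\nu=0$. This does not change $\nu$ or $\eta$. Let $\varsigma_u$ be the self-dual harmonic part of $\varsigma$ for the new structure. Its derivative $\dot\varsigma$ at $u=0$ is closed and has anti-self-dual part $k^T\varsigma$. The expression (2.2) is symmetric and does not involve $u$, so

$$\frac d{du}\Big|_{u=0}\int\mathcal J_u\varsigma_u\wedge\varsigma_u=2\int(\varsigma-L_V\eta)\wedge\dot\varsigma=-2\int\eta'\wedge\dot\varsigma=2\int\langle k\eta',\varsigma\rangle .$$

Suppose that this vanishes for all such $k$. Then at each point where $\eta\ne0$, either $\varsigma$ is proportional to $\nu$ or $\eta'$ is proportional to $\eta$. One of these holds on an open set.

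- In the first case, $\varsigma$ is a constant multiple of $\nu$. Then $a_\varsigma=0$ and $\mathcal J\varsigma=\varsigma\neq0$.
- In the second case, $\eta'$ is a constant multiple of $\eta$. Then $\varsigma+\eta'$ is in $L^2$, hence exact, and so $\varsigma=0$.

Both are impossible. Thus some $k$ gives a non-zero derivative, and then $\mathcal J_u$ has a smaller kernel than $\mathcal J$ for small $u\ne0$. Finitely many such steps make the data regular. ∎

### b) Persistence

The next proof uses the following theorem of He, Parker and Walpuski [HPW]. Consider the $\mathbb Z/2$ harmonic self-dual 2-forms with $Z$ a smooth surface and $|\nu|$ comparable to $r^{1/2}$ near $Z$. As the metric varies, these form a tame Fréchet manifold. Its projection to the space of metrics is a submersion, and the variation of $\nu$ identifies the tangent space to a fiber with $\mathcal H^+$. (The statement in [HPW] is for forms modulo scaling.) The forms near a given one thus make up a smooth family, parametrized by the metric and by a neighborhood of $0$ in $\mathcal H^+$.

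**Proposition 8.2**: *Let $(\nu,\eta)$ be regular limit data for $g_0$, with class $\mathfrak c_0=[\nu+\eta]$. For each $(g,\mathfrak c)$ near $(g_0,\mathfrak c_0)$, there are regular limit data for $g$ with class $\mathfrak c$. These data, and their branch sets, converge to the given ones as $(g,\mathfrak c)\to(g_0,\mathfrak c_0)$.*

***Proof of Proposition 8.2***: Pull back the members of the family by diffeomorphisms so that $Z$, its normal planes and their conformal structures are fixed. By Lemma 2.1, the members near $\nu$ are simple. Let $F$ denote the harmonic representative of $\mathfrak c$ for a given member $\nu'$. The equation to solve is $F^+-\nu'=0$ in $\mathcal H^+$.

Differentiate along the fiber over $g_0$. The pulled back metric changes by $L_Vg_0$ for some vector field $V$. Then $\dot\nu=\varsigma+L_V\nu$, where $\varsigma\in\mathcal H^+$ is the variation of $\nu$. Lemma 2.1 says that $\dot\nu=O(r^{1/2})$, so the normal part of $V$ along $Z$ is $-V_\varsigma$.

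Meanwhile, $\dot F$ is exact, and the derivative of $F^-$ has self-dual part $(L_V\eta)^+$. The derivative of $F^+-\nu'$ is therefore

$$-\Pi^+(L_V\eta)^+-\varsigma=-\mathcal J\varsigma .$$

This is an isomorphism, so the finite dimensional implicit function theorem with parameters applies. The new data are regular because $\mathcal J$ varies continuously, by (2.2) and Lemma 2.1. ∎

## 9. Simple forms on any 4-manifold, and the proofs of Theorems 1–3

### a) The construction

**Proposition 9.1**: *Every closed, connected, oriented 4-manifold has a metric with a simple form such that $Z$ is a union of tori, $L_0$ is trivial, and $H^2$ has a non-zero rational null vector.*

The idea is to make a form that vanishes along circles and then to replace each circle by a branched torus. The three-dimensional analog of that replacement is used in [Y2] and [CH].

***Proof of Proposition 9.1***: The proof has six parts. It repeatedly patches two closed forms that are close and cohomologous on a shell where they are symplectic. This is done by cutting off a small primitive of their difference, and the result is still symplectic on the shell.

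*Part 1*: By Theorem 1.5 of [CH], there is a metric on $S^3$ with a $\mathbb Z/2$ harmonic 1-form $a$ that is branched along a two-component link, with $|a|$ comparable to $r^{1/2}$ near the link. Then $\nu^0=dt\wedge a+*a$ is closed and self-dual on $S^1\times S^3$. It is branched along a union $Z$ of two tori.

Let $B_\delta\subset S^3$ be a ball of small radius $\delta$ that is far from the link. On $S^1\times B_{2\delta}$, the form $\nu^0$ has a primitive bounded by $c_0\delta$. Cut off this primitive to get a closed form $\nu^\delta$ that vanishes near $S^1\times B_\delta$ and obeys $\|\nu^\delta-\nu^0\|\le c_0\delta^{3/2}$.

The manifold $S^1\times(S^3-B_\delta)$ is $S^1\times B^3$, so it embeds in $X$. Extend the metric arbitrarily, extend $\mathcal I$ trivially, and extend $\nu^\delta$ by zero. The Hodge decomposition on $X$ gives

$$\|\nu^\delta-\Pi^+\nu^\delta\|\le\sqrt2\,\|(\nu^\delta)^-\|\le c_0\delta^{3/2}.$$

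So $\Pi^+\nu^\delta$ is $C^\infty$-close to $\nu^0$ on a fixed shell around $Z$ where $\nu^0$ is symplectic.

*Part 2*: Let $X'$ be the complement of a thin closed tube around $Z$ that lies inside the shell. The operator $(d^-,d^*)$ on $\mathcal I$-valued 1-forms is of Dirac type, and $X'$ is connected and non-compact. By the Lax-Malgrange approximation theorem [M], solutions near a small closed ball can be approximated by solutions on $X'$. There are local solutions $b$ with any prescribed value of $db\in\Lambda^+$ at a point, as one sees by rescaling from the flat case.

It follows that there are finitely many global solutions $b_i$ such that the forms $db_i$ span $\Lambda^+\otimes\mathcal I$ at each point of the shell and its exterior. By Sard's theorem, adding a small, generic combination of them makes $\Pi^+\nu^\delta$ transverse to zero there.

Patch the result to $\nu^0$ across the shell, which has no twisted cohomology. This gives a closed form $\nu$ that equals $\nu^0$ near $Z$. It is symplectic off $Z$ except along a finite set of circles, where it is near-symplectic in the sense of [Pe]. The bundle $\mathcal I$ is trivial on each circle, because $\nabla\nu$ identifies the circle's orientable normal bundle with $\Lambda^+\otimes\mathcal I$.

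*Part 3*: Let $Q=\frac12(x_1^2+x_2^2-2x_3^2)$ and $\Omega=dt\wedge dQ+*dQ$. Honda's theorem ([Ho, Theorem 5]; see also [Pe, Section 3]) modifies $\nu$ near each circle, without changing the zero set, so that it equals one of two models there. The *untwisted* model is $\Omega$ on $\mathbb R/\mathbb Z\times B^3$. The *twisted* model is $\Omega$ on the mapping torus of $(x_1,x_2,x_3)\mapsto(x_1,-x_2,-x_3)$. A possible sign is absorbed in the trivialization of $\mathcal I$.

The twisted circles can be removed (compare [Pe, Remark 1.9]). Here is a local way to do it. Take a small $\delta>0$, and let $p(x_2)$ be an even function that equals $\frac12x_2^2$ for $|x_2|\ge\delta$. Require that $p'$ have exactly three zeros, all simple, and that $-\frac12\le p''\le c_0$. Let $\chi(x_1,x_3)$ be a fixed radial cut-off function that equals 1 near 0. Set

$$f=Q+\chi\,(p-\tfrac12x_2^2),\qquad Y=\nabla Q+\mathrm{curl}\big(\chi\,(p'-x_2)\,x_3\,e_1\big).$$

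The form $dt\wedge df+\iota_Y\mathrm{vol}$ is closed, descends to the mapping torus, and equals $\Omega$ outside a compact set. Its square is $2(Y\cdot\nabla f)$ times the volume form.

Where $\chi=1$, one has $Y\cdot\nabla f=x_1^2+p'^2+2(1+p'')x_3^2$. Where $\chi\ne1$ and $|x_2|\le\delta$, one has $Y\cdot\nabla f\ge x_1^2+x_3^2-c_0\delta>0$. So the new form is near-symplectic, with zeros where $x_1=x_3=p'=0$.

The circle $x_2=0$ is untwisted. Indeed, the Hessian of $f$ there has signs $(+,-,-)$, and the monodromy fixes the distinguished $x_1$-axis. The other two zeros of $p'$ give a single circle with trivial monodromy, which is also untwisted. Apply Honda's theorem again. All circles now have the untwisted model.

*Part 4*: The function used next is the rotationally symmetric case of the examples of Donaldson [D2] and Yan [Y1]. Introduce coordinates $(\xi,\zeta)\in\mathbb R\times[-1,1]$ by

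$$x_3=\xi\zeta,\qquad x_1^2+x_2^2=(1+\xi^2)(1-\zeta^2).$$

With the axial angle, these describe the double cover of $\mathbb R^3$ branched along the unit circle $\xi=\zeta=0$. Set

$$\Gamma=(3\xi^2+1)\arctan\xi+3\xi,\qquad f=(3\zeta^2-1)\Gamma+4\arctan\xi .$$

This $f$ is odd under $(\xi,\zeta)\mapsto(-\xi,-\zeta)$. It is harmonic because $((1+\xi^2)\Gamma')'=6\Gamma$. Near the branch circle, $f=-4\,\mathrm{Re}(\xi+i\zeta)^3$ to leading order, so $|df|$ is comparable to $r^{1/2}$.

There are no other critical points. Off the axis, $\partial_\zeta f=6\zeta\Gamma$ vanishes only if $\xi\zeta=0$. Meanwhile

$$\partial_\xi f=(3\zeta^2-1)\Gamma'+\frac4{1+\xi^2},$$

and $\Gamma'\ge4$, with equality only at $\xi=0$. Thus $\partial_\xi f$ is non-zero on the axis, and it is non-zero where $\xi\zeta=0$ except on the branch circle.

As $\xi\to\infty$, one has $f=-3\pi Q+\text{constant}+O(1/|x|)$. Let $f_\delta(x)=-\frac{\delta^2}{3\pi}f(x/\delta)$ and

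$$\Omega_\delta=dt\wedge df_\delta+*df_\delta .$$

This form is closed, self-dual, branched along a torus, and nowhere zero off that torus. It converges to $\Omega$ as $\delta\to0$ on any fixed shell around the circle $x=0$.

*Part 5*: The form $\Omega_\delta$ has a small flux through the sphere that links the circle, whereas $\Omega$ has none. This must be corrected before patching.

Off $Z$ and the circles, the orthogonal complement of $\nu$ in $\Lambda^+\otimes\mathcal I$ is a plane bundle whose orientation bundle is $\mathcal I$. Let $K$ be its Euler form, which is closed and $\mathcal I$-valued. Change $K$ by an exact form so that it vanishes near $Z$. The integral of $K$ over a linking sphere is $\pm2$. The sign is the same for all circles, because they all have the same model.

There are thus numbers $u_\delta\to0$ such that $\nu+u_\delta K$ is cohomologous to $\Omega_\delta$ on the shell around every circle. For small $\delta$, patch these forms across the shells, and tensor $\mathcal I$ with the line bundles of the models. Add the new tori to $Z$, and again call the form $\nu$. It is now symplectic on all of $X-Z$.

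*Part 6*: Near $Z$, the form $\nu$ is self-dual for a smooth metric, with $|\nu|$ comparable to $r^{1/2}$. The conformal structures at a point that make a given positive 2-form self-dual form a contractible set, and this set does not depend on the sign of the form. So the metric extends over $X$ with $\nu$ self-dual. Thus $\nu$ is simple.

The bundle $L_0$ is a tensor product of bundles that are each trivial outside a copy of $S^1\times B^3$. On that copy, each is pulled back from a bundle on $B^3$ that is trivialized on the boundary. Since $H^2(B^3,\partial B^3;\mathbb Z)=0$, the bundle $L_0$ is trivial.

Finally, the harmonic form $a$ shows that the link complement in $S^3$ has non-zero twisted first cohomology. By Poincaré duality, it has rational classes $h$ and $h'$ of degrees 1 and 2 with non-zero product. Represent them by forms with compact support away from the link and from $B_\delta$. The classes $dt\wedge h$ and $h'$ on $X-Z$ then have non-zero product, and the first has square zero. Each can be represented by a form that vanishes near the zero circles, because $H^2(S^1\times B^3)=0$. So these classes survive Parts 3–5 with the same products. ∎

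### b) The proofs of the theorems

***Proof of Theorem 2***: For the first bullet, the data $(\nu,0)$ are regular. Apply Proposition 8.2 with $g$ fixed and with rational classes that converge to $[\nu]$. This gives regular, rational data that converge to $(\nu,0)$. Use Theorem 4 for each of them, and take a diagonal sequence.

For the second bullet, Lemma 8.1 gives regular, rational, null data for metrics arbitrarily close to $g$. Proposition 8.2, with the class fixed, gives such data for all metrics in a neighborhood of each of these. Theorem 4 then gives the sequences on $P_0$, for every $m\ne0$. ∎

***Proof of Theorem 1***: Apply the second bullet of Theorem 2 to the form from Proposition 9.1. The bundle $P_0$ is the product bundle because $L_0$ is trivial. ∎

***Proof of Theorem 3***: Take a holomorphic section of $K_X^2$ with smooth zero locus $Z$, and let $\nu$ be the real part of its square root. This form is simple for any Kähler metric.

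The curve $Z$ has Euler characteristic $-6K_X^2$ and self-intersection $4K_X^2$. The anti-invariant cohomology of the double cover therefore has Euler characteristic $\chi(X)+6K_X^2$ and signature $\mathrm{sign}(X)-2K_X^2$. It follows that

$$\dim\mathcal H^+\ge1+b^+(X)+2K_X^2,\qquad\dim\mathcal H^-\ge1+b^-(X)+4K_X^2 .$$

The intersection form on $H^2$ is thus indefinite with rank at least 5. By Meyer's theorem [S], it has a rational null vector. So the second bullet of Theorem 2 applies.

It remains to check the hypothesis of Proposition 7.1 for the nearby metrics and forms $\nu'$. The Kähler form is orthogonal to $\nu$, and along $Z$ it is a multiple of $\tau^1$ for the frames of Section 4b. For a nearby metric, choose a smooth unit section $\tau'$ of $\Lambda^+$ that is close to the normalized Kähler form and equals $\tau^1$ along the branch set.

By Lemma 2.1, the section $\langle\tau',\nu'\rangle\nu'/|\nu'|^2$ is uniformly small and is $O(r)$, so it is Lipschitz. Subtract it from $\tau'$ and normalize to get the required section $\tau$. Proposition 7.1 now bounds the spectral flow, and so the spectral flow is constant along a subsequence. ∎

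## References

[CH] J. Chen and S. He, *Examples of $\mathbb Z/2$-harmonic 1-forms*, arXiv:2609.18915.

[DW] A. Dold and H. Whitney, *Classification of oriented sphere bundles over a 4-complex*, Ann. of Math. 69 (1959).

[D1] S. K. Donaldson, *Deformations of multivalued harmonic functions*, Q. J. Math. 72 (2021), 199–235.

[D2] S. K. Donaldson, *Twistor construction of some multivalued harmonic functions on $\mathbb R^3$*, preprint (2025).

[HPW] S. He, G. J. Parker and T. Walpuski, *The universal moduli space of non-degenerate $\mathbb Z/2\mathbb Z$ harmonic spinors*, arXiv:2609.02848.

[Ho] K. Honda, *Local properties of self-dual harmonic 2-forms on a 4-manifold*, J. Reine Angew. Math. 577 (2004); arXiv:dg-ga/9705010.

[M] B. Malgrange, *Existence et approximation des solutions des équations aux dérivées partielles et des équations de convolution*, Ann. Inst. Fourier 6 (1956).

[MSWW] R. Mazzeo, J. Swoboda, H. Weiss and F. Witt, *Ends of the moduli space of Higgs bundles*, Duke Math. J. 165 (2016).

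[P1] G. J. Parker, *Concentrating local solutions of the two-spinor Seiberg-Witten equations on 3-manifolds*, arXiv:2210.08148.

[P2] G. J. Parker, *Gluing $\mathbb Z_2$-harmonic spinors and Seiberg-Witten monopoles on 3-manifolds*, arXiv:2402.03682.

[Pe] T. Perutz, *Zero-sets of near-symplectic forms*, J. Symplectic Geom. 4 (2006); arXiv:math/0601320.

[S] J.-P. Serre, *A Course in Arithmetic*, Springer, 1973, Chapter IV.

[T1] C. H. Taubes, *The behavior of sequences of solutions to the Vafa-Witten equations*, arXiv:1702.04610.

[T2] C. H. Taubes, *Spectral flow calculations for reducible solutions to the massive Vafa-Witten equations*, arXiv:2401.13419.

[T3] C. H. Taubes, *Non-convergent sequences of solutions to the massive Vafa-Witten equations with 'interesting' $\mathbb Z/2\mathbb Z$ self-dual harmonic 2-form limits*, arXiv:2409.14959.

[Te] N. Teleman, *The index of signature operators on Lipschitz manifolds*, Publ. Math. IHÉS 58 (1983).

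[VW] C. Vafa and E. Witten, *A strong coupling test of S-duality*, Nuclear Phys. B 431 (1994).

[Y1] D. Yan, *A construction of non-degenerate $\mathbb Z_2$-harmonic functions on $\mathbb R^n$*, arXiv:2503.19286.

[Y2] D. Yan, *On nondegenerate $\mathbb Z_2$-harmonic 1-forms with shrinking branching sets*, arXiv:2510.07678.
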